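\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\renewcommand{\o}{\otimes}
\DeclareMathOperator{\MC}{\mathsf{MC}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Gauge fixing and Lipschitz maps from Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

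Let $Y$ be a closed oriented Riemannian manifold of dimension $n$. Gromov \cite{Gromov} calls $Y$ \emph{elliptic} if there is a Lipschitz map $f:\R^n\to Y$ of positive asymptotic degree:
\[
  \limsup_{R\to\infty}\ \frac{1}{R^n}\int_{B_R}f^*\vol_Y>0 .
\]
Tori and spheres are elliptic, and Gromov asked which other manifolds are. In this paper, we answer this question for simply connected manifolds.

Berdnikov, Guth and Manin \cite{BGM} found a necessary condition: if $Y$ is elliptic, the algebra $H^*(Y;\R)$ embeds in the exterior algebra $\Lambda^*\R^n$ of constant forms. They also proved that the condition is sufficient when $Y$ is simply connected and formal. Such manifolds are scalable, in the sense of Berdnikov and Manin \cite{BM}, and the map $f$ is built from their self-maps. The non-formal case was left open; see Manin and Prywes \cite{MP} for further obstructions and discussion. One might expect Massey products to obstruct ellipticity, since they do obstruct periodic maps: a manifold receiving a map of nonzero degree from a torus is formal (Milivojevi\'c, Stelzig and Zoller \cite{MSZ}). Our main theorem shows that there is no such obstruction.

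\begin{theorem}\label{main}
  Let $Y$ be a compact simply connected Riemannian manifold, of any dimension, and let $\varphi:H^*(Y;\R)\to\Lambda^*\R^n$ be a morphism of graded algebras. There are a Lipschitz map $f:\R^n\to Y$ and a number $\theta<1$ such that, for every closed form $\omega$ on $Y$,
  \[
    f^*\omega=\varphi[\omega]+d\eta,\qquad |\eta(x)|=O(1+|x|^\theta).
  \]
\end{theorem}

\begin{corollary}\label{elliptic}
  A closed simply connected $n$-manifold $Y$ is elliptic if and only if $H^*(Y;\R)$ embeds in $\Lambda^*\R^n$ as a graded algebra.
\end{corollary}

For example, let $Y$ be the pullback of the Hopf bundle $S^7\to S^4$ by a map $S^2\times S^2\to S^4$ of degree one. Its cohomology has a basis $1,a,b,a^*,b^*,aa^*=bb^*$, with $a,b$ of degree $2$, and all other products of classes of positive degree vanish. The Massey product $\langle a,a,b\rangle$ is nonzero and has no indeterminacy, so $Y$ is not formal. It is nevertheless elliptic: send $a,b,a^*,b^*$ to the forms $dx_{12}$, $dx_{13}$, $dx_{34567}$, $-dx_{24567}$.

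Gromov also asked how ellipticity is related to the existence of a nonconstant quasiregular map $\R^n\to Y$. Heikkil\"a and Pankka \cite{HP} proved that such a map forces $H^*(Y;\R)$ to embed in $\Lambda^*\R^n$. Corollary \ref{elliptic} thus gives one of the two implications: \emph{a closed simply connected quasiregularly elliptic manifold is elliptic}. We have nothing to say about the other.

The same method determines the exponent in a second problem of Gromov \cite{GromovQ}. Given $z\in\pi_k(Y)$ of infinite order, let $\Delta_z(T)$ be the largest integer $N$ such that $Nz$ has a $T$-Lipschitz representative. The growth of $\Delta_z$ is known for scalable spaces \cite{BM}, and up to logarithmic factors for formal spaces \cite{BGM}. Recall that $\pi_*(Y)\o\Q$ is the homology of Quillen's minimal model of $Y$, a free Lie algebra. Let $\ell(z)$ be the largest $\ell$ such that $z$ is represented by a cycle whose terms all have bracket length at least $\ell$.

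\begin{theorem}\label{distortion}
  Let $Y$ be a compact simply connected Riemannian manifold. For every $\eps>0$ and all sufficiently large $T$,
  \[
    T^{k+\ell(z)-1-\eps}\le\Delta_z(T)\le C\,T^{k+\ell(z)-1}.
  \]
\end{theorem}

In particular, the exponent is always an integer. As far as we know, the lower bound is new for non-formal $Y$.

Our starting point is Getzler's method for solving the Maurer--Cartan equation of a nilpotent dg Lie algebra \cite{Getzler}. He fixes a gauge by means of a contraction of the de~Rham complex of a simplex, either the radial one or that of Dupont \cite{Dupont}. A solution is then determined, through a finite iteration, by linear data. Two features of this method matter here: the iteration comes with estimates, and the linear data make no reference to the differential of the Lie algebra.

The second feature lets us carry a solution from one differential to a nearby one. Following Halperin and Stasheff \cite{HS}, regard the model of $Y$ as a deformation of the model of a formal space. At the length scale $r$, the deformation parameter has size $1/r$. Thus, on a single large cell, we may pass to the formal space, improve the solution there, and return. Repeating this at every scale costs a factor $r^\eps$ in the Lipschitz constant, and gives Theorem~\ref{distortion}. To prove Theorem \ref{main}, we confine this loss to a sparse system of walls, and then absorb it by corrugating the walls, in the manner of Nash \cite{Nash}. The passage from forms to maps is made by Manin's shadowing principle \cite{Manin}.

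\section{Maurer--Cartan forms and gauge fixing}

In this section, we introduce the norms used throughout the paper, and give quantitative versions of Getzler's lemmas.

We write $\Omega(X)$ for Whitney's algebra of flat forms on a polyhedron or Riemannian manifold $X$ \cite{Whitney}: these are the bounded measurable forms with bounded differential. Flat forms pull back under Lipschitz maps, restrict to subpolyhedra without increase of the supremum norm $|\cdot|$, and glue. Stokes's theorem and de~Rham's theorem hold for them.

Let $Y$ be compact and simply connected. Quillen's minimal model of $Y$ (see \cite{Quillen}, \cite{FHT}) is the free graded Lie algebra $\g$ on the space $V$ with $V^{1-k}=H_k(Y;\R)$, $k\ge2$, with a differential
\[
  \p=\p_2+\p_3+\dotsb
\]
defined over $\Q$, where $\p_i$ takes $V$ to brackets of length $i$. Give $H_k(Y;\R)$ \emph{weight} $k$, and let $\g_{\ell,w}$ be the span of the brackets of length $\ell$ and weight $w$. It lies in degree $\ell-w$, and vanishes unless $w\ge2\ell$. For $0\le s\le1$, let $\g(s)$ be the same graded Lie algebra with differential
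\[
  \p^s=\p_2+s\,\p_3+s^2\p_4+\dotsb .
\]
Thus $\g(1)=\g$, while $\g(0)$ is the model of the formal space with the same cohomology as $Y$. Multiplication by $t^w$ on $\g_{\ell,w}$ defines an isomorphism $\rho_t:\g(s)\to\g(ts)$.

The set $\MC(X,\g(s))$ of \emph{Maurer--Cartan forms} consists of the $\alpha\in(\Omega(X)\o\g)^1$ with
\[
  d\alpha+\p^s\alpha+\half[\alpha,\alpha]=0 .
\]
A \emph{gauge} $\xi\in(\Omega(X)\o\g)^0$ acts on this set by
\begin{equation}\label{action}
  e^\xi\cdot\alpha=\alpha-\sum_{j\ge0}\frac{\ad(\xi)^j\bigl(d\xi+\p^s\xi+[\alpha,\xi]\bigr)}{(j+1)!}.
\end{equation}
We write $\alpha\sim\beta$ for gauge equivalence, and say that it is relative to $A\subset X$ if $\xi|_A=0$. The component $\alpha_{\ell,w}$ is a form of degree $w-\ell+1\ge\ell+1$, and $\xi_{\ell,w}$ is a form of degree $w-\ell\ge\ell$. Hence only finitely many components occur, and $\ell\le\dim X$. We denote by $\alpha_\ell$ the part of length $\ell$. The form $\alpha_1$ is closed, and $(e^\xi\cdot\alpha)_1=\alpha_1-d\xi_1$.

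To say that $\g$ is a model of $Y$ means that there is a form $\mu\in\MC(Y,\g)$ inducing a quasi-isomorphism from the Chevalley--Eilenberg algebra $C^*(\g)$ to $\Omega(Y)$. The class of $\mu_1$ is the tautological element of $H^*(Y;\R)\o V$. Fix $\mu$, and fix norms on the spaces $\g_{\ell,w}$.

\begin{definition}
  A form $\alpha$ of total degree $1$ is \textbf{$(M,r)$-bounded} if $|\alpha_{\ell,w}|\le M^wr^{\ell-1}$ for all $\ell$ and $w$. A gauge $\xi$ is $(M,r)$-bounded if $|\xi_{\ell,w}|\le M^wr^\ell$ and $d\xi$ is $(M,r)$-bounded. The \textbf{dilatation} $\Dil(\alpha)$ is the least $T$ such that $|\alpha_{\ell,w}|\le T^{w-\ell+1}$ for all $\ell$ and $w$.
\end{definition}

We call $M$ the amplitude and $r$ the scale. A $T$-Lipschitz map $f$ has $\Dil(f^*\mu)\le CT$. The following two facts are read off from the definition and from \eqref{action}.
\begin{enumerate}
\item[(B1)] If $Mr\ge1$, and $\alpha$, $\xi$ and $\xi'$ are $(M,r)$-bounded, then $e^\xi\cdot\alpha$ and $\log(e^\xi e^{\xi'})$ are $(CM,r)$-bounded.
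\item[(B2)] Dividing the metric of $X$ by $r$ and applying $\rho_{1/Mr}$ identifies $\MC(X,\g)$ with $\MC(X,\g(s))$, where $s=1/Mr$. It takes $(M',r')$-bounded forms and gauges to $(M'/M,r'/r)$-bounded ones.
\end{enumerate}

Let $D$ be a unit cube of dimension $k$, and let $h$ be the radial homotopy operator centred at a point of $D$. It is bounded for the supremum norm, and $dh+hd$ is the identity on forms of positive degree. The next lemma is the iteration of \cite[\S4]{Getzler}.

\begin{lemma}\label{radial}
  For each closed $\nu\in(\Omega(D)\o\g)^1$, the equation
  \[
    \alpha=\nu-h\bigl(\p^s\alpha+\half[\alpha,\alpha]\bigr)
  \]
  has a unique solution $\alpha(s)$, and $\nu\mapsto\alpha(s)$ is a bijection onto $\MC(D,\g(s))$. If one of the forms $\nu$, $\alpha(s)$ has norm at most $B$, then $|\alpha(s)-\alpha(s')|\le C(B)\,|s-s'|$.
\end{lemma}
\begin{proof}
  Put $Q=\p^s\alpha+\half[\alpha,\alpha]$. Since $Q_\ell$ involves only components of length less than $\ell$, the equation determines $\alpha$ recursively. It is a polynomial in $s$ whose coefficients are bounded in terms of $|\nu|$. The curvature $F=d\alpha+Q$ equals $Q-dhQ=h\,dF$. By the Bianchi identity, $F=-h(\p^sF+[\alpha,F])$, so $F=0$ by induction on length. Conversely, if $\alpha$ is a Maurer--Cartan form, then $\nu=\alpha+hQ=dh\alpha$ is closed.
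\end{proof}

Let $\varpi$ denote a $k$-form on $D$ of integral $1$. Transporting Dupont's operator from the simplex to $D$, we obtain an operator $\kappa$ on forms vanishing on $\p D$, with
\[
  d\kappa+\kappa d=\mathrm{id}-\varpi\textstyle\int_D
\]
for a suitable $\varpi$. It is bounded for the supremum norm, being a finite sum of composites of radial homotopies multiplied by fixed forms (see \cite[\S3]{Getzler}).

\begin{lemma}\label{compare}
  Let $\alpha,\beta\in\MC(D,\g(s))$ have norm at most $B$.
  \begin{enumerate}
  \item There is a gauge with $e^\xi\cdot\alpha=\beta$ and $|\xi|+|d\xi|\le C(B)\,|\alpha-\beta|$. If $\alpha_1=\beta_1$, then $\xi_1=0$.
  \item If $\alpha$ and $\beta$ agree on $\p D$, there are a gauge $\xi$ vanishing on $\p D$ and a cycle $c\in\g(s)^{1-k}$ with $e^\xi\cdot\alpha=\beta+\varpi\o c$. The norms of $\xi$, $d\xi$ and $c$ are bounded by a polynomial in $B$, uniformly in $s$.
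  \end{enumerate}
\end{lemma}
\begin{proof}
  For (1), suppose that we have chosen $\xi$ in lengths less than $\ell$, so that $e^\xi\cdot\alpha$ and $\beta$ agree in these lengths. By the Maurer--Cartan equation, their difference $\delta$ in length $\ell$ is closed. Set $\xi_\ell=h\delta$, so that $d\xi_\ell=\delta$, and continue.

  For (2), let $\delta$ be the difference of $e^\xi\cdot\alpha$ and $\beta+\varpi\o c$ in length $\ell$. It vanishes on $\p D$. The product of $\varpi$ with a form of positive degree is zero, so $d\delta=\pm\varpi\o(\p^sc)_\ell$. Integrating over $D$, we see that $(\p^sc)_\ell=0$, and hence that $\delta$ is closed. Set $\xi_\ell=\kappa\delta$ and $c_\ell=\int_D\delta$. In both cases, the estimates follow by induction on $\ell$.
\end{proof}

We record some variants. Part (2), without the estimates, holds with $S^{k-1}\times[0,1]$ in place of $D$, since its relative cohomology vanishes in degrees $2,\dotsc,k-1$. The proof of (1), with $h$ replaced by integration along $[0,1]$, shows that the two ends of a Maurer--Cartan form on $X\times[0,1]$ are gauge equivalent; we call such a form a \emph{homotopy}. Conversely, a gauge gives the homotopy $e^{t\xi}\cdot\alpha$. Finally, for $k\ge2$ and any cycle $c$, we have
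\[
  e^\xi\cdot(\alpha+\varpi\o c)=e^\xi\cdot\alpha+\varpi\o c .
\]
We may replace $\varpi$ by any other form $\varpi'$ of integral $1$, or change $c$ by a boundary $\p^sb$, using the gauges $\pm\kappa(\varpi-\varpi')\o c$ and $\pm\varpi\o b$.

For a Lipschitz map $f:(D,\p D)\to(Y,\mathrm{pt})$, part (2) gives $f^*\mu\sim\varpi\o c$ relative to $\p D$. The assignment $[f]\mapsto[c]$ is the standard isomorphism $\pi_k(Y)\o\R\cong H^{1-k}(\g)$, and is defined over $\Q$ (Sullivan \cite{Sullivan}, Berglund \cite{Berglund}).

The following theorem is the shadowing principle of Manin \cite[\S4]{Manin}. It applies to any simply connected finite complex or compact Riemannian manifold $Y$.

\begin{theorem}\label{shadow}
  Let $(X,A)$ be a simplicial pair, with the standard metric on simplices, and let $T\ge1$. Let $f:X\to Y$ be a Lipschitz map with $\Lip(f|_A)\le T$. Let $\alpha\in\MC(X,\g)$ satisfy $\Dil(\alpha)\le T$ and $\alpha\sim f^*\mu$ relative to $A$. Then $f$ is homotopic relative to $A$ to a $CT$-Lipschitz map $f'$, and there is a homotopy from $\alpha$ to ${f'}^*\mu$ of dilatation at most $CT$. The constant $C$ depends only on $Y$, its model, and $\dim X$.
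\end{theorem}

Manin states this for morphisms from the minimal Sullivan model to $\Omega(X)$. The two formulations agree because $\MC(X,\g)$ is the set of morphisms $C^*(\g)\to\Omega(X)$, and $C^*(\g)$ is the tensor product of the minimal model with a contractible algebra $\Lambda(U\oplus dU)$. On $U$, one interpolates linearly.

\section{Extension over a cube}

In this section, we show that a Maurer--Cartan form whose scale is small on the boundary of a cube can be given small scale on the whole cube, provided that $s$ is small. The first two lemmas concern the formal case. They are weak forms of results of \cite{BM} and \cite{BGM}, and the telescoping argument in the second comes from those papers; we give proofs in the form that we need.

Fix an integer $n$ and a number $0<\eps<1$. Constants may depend on both.

\begin{lemma}\label{selfmap}
  There are a finite simply connected complex $N$ with a model $m\in\MC(N,\g(0))$, an integer $p\ge2$, and a map $\psi:N\to N$, such that $\psi^*m\sim\rho_pm$ and $\Lip(\psi^j)\le Cp^{(1+\eps)j}$ for all $j$.
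\end{lemma}
\begin{proof}
  Realize $\g(0)$ by a complex $N$ with one cell for each element $v$ of a rational basis of $V$, attached along a multiple of $\p_2v$. Its cellular differential vanishes. We make it a polyhedron as follows. Starting from the skeleton $N_{k-1}$, add the mapping cylinders of simplicial attaching maps $\p[0,1]^k\to N_{k-1}$, obtaining $N_k'$; then glue in the cubes $[0,1]^k$, obtaining $N_k$. For a suitable $p\ge2$, the automorphism $\rho_p$ is realized by a self-map $\psi$ of $N$ (Sullivan \cite[\S12]{Sullivan}; see Manin \cite{Weights} for a complete proof). It acts on $H_k(N;\Z)=H_k(N_k,N_k')$ by $p^k$.

  Working up the skeleta and using the relative Hurewicz theorem, we may deform $\psi$ to a piecewise linear map with the following properties. It maps $N_k'$ into $N_{k-1}$. In each of the cubes $[0,1]^k$, it maps $p^k$ disjoint subcubes of side $p^{-1-\eps}$ onto that cube by homotheties, and it maps their complement into $N_k'$. Along any orbit of $\psi$, all but $2\dim N$ of the steps are then either homotheties of ratio $p^{1+\eps}$ or start at the base point. This bounds the derivative of $\psi^j$ on each simplex of a triangulation on which $\psi,\dotsc,\psi^j$ are linear.
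\end{proof}

\begin{lemma}\label{fill}
  Let $3\le k\le n$, and let $\alpha\in\MC(D,\g(0))$ satisfy $\Dil(\alpha|_{\p D})\le T$, where $T\ge2$. Then $\alpha|_{\p D}$ extends to a form $\beta\in\MC(D,\g(0))$ with $\Dil(\beta)\le CT^{1+2\eps}$, which vanishes on the concentric cube of side $\half$.
\end{lemma}
\begin{proof}
  We may assume that $T=p^J$. Put $S=\p D$, $T_j=p^{J-j}$ and $\beta_j=\rho_p^{-j}\alpha|_S$, for $0\le j\le J$. Then $\Dil(\beta_j)\le T_j$, and $\beta_j\sim0$ by Lemma \ref{compare}(1). Theorem \ref{shadow}, applied to $N$, gives nullhomotopic $CT_j$-Lipschitz maps $g_j:S\to N$, and homotopies from $\beta_j$ to $g_j^*m$ of dilatation at most $CT_j$. Concatenating the homotopies
  \[
    g_j^*m\simeq\beta_j=\rho_p\beta_{j+1}\simeq\rho_p\,g_{j+1}^*m\simeq(\psi g_{j+1})^*m,
  \]
  we obtain a form $\Phi_j$ on $S\times[0,1]$ of dilatation at most $CT_j$.

  The maps $g_j$ and $\psi g_{j+1}$ are both nullhomotopic, so they are joined by a Lipschitz homotopy $G_j$, which we may take to be constant on a small cube. Relative to the ends, we have $G_j^*m\sim\Phi_j+\varpi\o c$ for some cycle $c$. By inserting an element of $\pi_k(N)$ in the small cube, we can change $[c]$ by any element of a fixed lattice of full rank in $H^{1-k}(\g(0))$. We may therefore assume that $|c|\le C$. Theorem \ref{shadow} now allows us to take $G_j$ to be $CT_j$-Lipschitz. By the Arzel\`a--Ascoli theorem, $g_J$ has a $C$-Lipschitz nullhomotopy $G_J$.

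  The maps $\psi^jG_j$, $0\le j\le J$, have Lipschitz constant at most $Cp^{(1+\eps)j}T_j\le CT^{1+\eps}$, and together they form a nullhomotopy of $g_0$. Pull back $m$ by these maps, and precede the result by the homotopy from $\beta_0$ to $g_0^*m$. Placing these $J+2$ homotopies in the shell between $\p D$ and the concentric cube costs a factor $CJ\le CT^\eps$.
\end{proof}

\begin{proposition}\label{extend}
  Let $k\le n$, $\lambda\ge2$ and $0\le s\le\lambda^{-n}$. Suppose that $\alpha\in\MC(D,\g(s))$ is $(1,1)$-bounded, and that $\alpha|_{\p D}$ is $(1,1/\lambda)$-bounded. There is a $(C\lambda^\eps,1)$-bounded gauge $\xi$, vanishing on $\p D$, such that $e^\xi\cdot\alpha$ is $(C\lambda^\eps,1/\lambda)$-bounded. The constant $C$ is independent of $\lambda$ and $s$.
\end{proposition}
\begin{proof}
  If $k\le2$, then $\alpha=\alpha_1$ and we take $\xi=0$. Let $k\ge3$. Call a quantity \emph{moderate} if it is at most $C\lambda^{A\eps}$, where $A$ depends only on $\g$ and $n$. Since $\eps$ is arbitrary, it suffices to obtain moderate amplitudes.

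  By Lemma \ref{radial}, there is a form $\alpha'\in\MC(D,\g(0))$ with $|\alpha-\alpha'|\le Cs$. Its restriction to $\p D$ is $(C,1/\lambda)$-bounded, so $\Dil(\rho_\lambda\alpha'|_{\p D})\le C\lambda$. Apply Lemma \ref{fill} to $\rho_\lambda\alpha'$, and then apply $\rho_\lambda^{-1}$. We obtain a form $\beta\in\MC(D,\g(0))$ which agrees with $\alpha'$ on $\p D$, vanishes on the concentric cube, and has moderate amplitude at scale $1/\lambda$. By Lemma \ref{compare}(2), a moderate gauge relative to $\p D$ takes $\alpha'$ to $\beta+\varpi\o c$, with $c$ moderate.

  We next represent $c$ at scale $1/\lambda$. Choose $j$ with $p^{j-1}<\lambda\le p^j$, and let $m_i=\rho_p^{-i}(\psi^i)^*m$. By Lemma \ref{selfmap}, the form $m_j$ has moderate amplitude at scale $1/\lambda$. If $\psi^*m=e^\zeta\cdot\rho_pm$, then the gauge $\rho_p^{-i}(\psi^{i-1})^*\zeta$ takes $m_{i-1}$ to $m_i$. For $i\le j$, these gauges and their differentials are moderate. Their composite is moderate too, since $j=O(\log\lambda)$ and the group of gauges is nilpotent.

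  The homology of $\g(0)$ is graded by weight. Hence we may fix cycles $z_i$ of pure weight $w_i$, and Lipschitz maps $f_i:(D,\p D)\to(N,\mathrm{pt})$ with $f_i^*m\sim\varpi\o z_i$ relative to $\p D$, such that the classes $[z_i]$ consist of a basis of $H^{1-k}(\g(0))$ and its negatives. Write
  \[
    c=\sum_it_i^{w_i}z_i+\p_2b,
  \]
  with $t_i\ge0$ and $b$ moderate. Fix disjoint cubes $D_i$ inside the concentric cube, and identify each of them with $D$. By the remarks following Lemma \ref{compare}, a moderate gauge replaces $\varpi\o c$ by the sum of the forms $\rho_{t_i}(\varpi\o z_i)$ placed in the cubes $D_i$. A further moderate gauge, relative to $\p D_i$, replaces each of these by $\rho_{t_i}f_i^*m_j$. Altogether, we have found a gauge $\xi$ vanishing on $\p D$, with $\xi$ and $d\xi$ moderate, which takes $\alpha'$ to a form of moderate amplitude at scale $1/\lambda$.

  Finally, let this same $\xi$ act on $\alpha$, using the differential $\p^s$. By \eqref{action}, the result differs from $e^\xi\cdot\alpha'$ by at most $s\le\lambda^{-n}$ times a moderate quantity. All lengths are at most $n$, so it also has moderate amplitude at scale $1/\lambda$.
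\end{proof}

\section{Change of scale}

We now apply Proposition \ref{extend} cell by cell, and deduce Theorem \ref{distortion}.

\begin{proposition}\label{step}
  Given $n$ and $\eps>0$, there is an integer $\lambda\ge4$ with the following property. Let $X$ be a finite complex of cubes of side $r$ and dimension at most $n$, and let $A$ be a subcomplex. Assign to each cube $\sigma$ a number $M(\sigma)\ge\lambda^n/r$, so that $M(\tau)\le M(\sigma)$ when $\tau$ is a face of $\sigma$. Suppose that $\alpha\in\MC(X,\g)$ is $(M(\sigma),r)$-bounded on every cube $\sigma$, and $(M(\sigma),r/\lambda)$-bounded on the cubes of $A$.

  Then there is a gauge $\xi$ vanishing on $A$ such that, on every cube $\sigma$, the gauge $\xi$ is $(\lambda^\eps M(\sigma),r)$-bounded and $e^\xi\cdot\alpha$ is $(\lambda^\eps M(\sigma),r/\lambda)$-bounded.
\end{proposition}
\begin{proof}
  We use Proposition \ref{extend} with exponent $\eps'=\eps/2n$. Suppose that after $k-1$ steps our form is $(EM(\sigma),r)$-bounded on every cube, and $(EM(\sigma),r/\lambda)$-bounded on the cubes which lie in $A$ or have dimension less than $k$. Initially $E=1$.

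  Let $\sigma$ be a $k$-cube not in $A$. Rescale by (B2), with $M=EM(\sigma)$. Then $s\le\lambda^{-n}$, so Proposition \ref{extend} gives a gauge on $\sigma$ which vanishes on $\p\sigma$. Together with the zero gauge on the other $k$-cubes, these define a gauge on the $k$-skeleton. Extend it over the higher cubes in order of dimension, by pulling back along the radial projection to the boundary and multiplying by a cutoff function. The extension vanishes on $A$, and is $(C\lambda^{\eps'}EM(\sigma),r)$-bounded on each $\sigma$. By (B1), the inductive hypothesis holds after $k$ steps, with $E$ replaced by $C\lambda^{\eps'}E$. After $n$ steps, we have lost a factor $C\lambda^{\eps/2}$, and this is at most $\lambda^\eps$ if $\lambda$ is large.
\end{proof}

Let $X$ be a finite complex and $f:X\to Y$ a Lipschitz map. Denote by $\|f\|$ the infimum of the $M\ge1$ such that $f^*\mu$ is gauge equivalent to an $(M,1)$-bounded form. Denote by $\Lip[f]$ the infimum of the $T\ge1$ such that $f$ is homotopic to a $T$-Lipschitz map.

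\begin{theorem}\label{norm}
  For every $\eps>0$, there is a constant $C=C(X,Y,\eps)$ such that
  \[
    C^{-1}\|f\|\le\Lip[f]\le C\,\|f\|^{1+\eps}.
  \]
\end{theorem}
\begin{proof}
  The first inequality holds because $w-\ell+1\le w$. For the second, subdivide $X$ into cubes, and rescale each to have side $1$. Let $n=\dim X$, and let $\alpha\sim f^*\mu$ be $(M,1)$-bounded. Apply Proposition \ref{step} repeatedly, with $A$ empty, subdividing the cubes each time. After $i$ steps, the form is $(M',r')$-bounded, with $M'=\lambda^{\eps i}M$ and $r'=\lambda^{-i}$. Stop as soon as $M'r'<\lambda^n$. Then $M'\le CM^{1/(1-\eps)}$, and the dilatation is at most $CM'$. Now apply Theorem \ref{shadow}, and recall that $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distortion}]
  Write $\ell=\ell(z)$. Elements of $\g^{1-k}$ of length $\ell'$ have weight $k+\ell'-1$. Let $c$ be a cycle representing $z$ whose terms have length at least $\ell$. If $f$ represents $Nz$, then $f^*\mu\sim N\varpi\o c$, so $\|f\|\le CN^{1/(k+\ell-1)}$. The lower bound follows from Theorem \ref{norm}.

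  Conversely, let $f:(D,\p D)\to(Y,\mathrm{pt})$ be a $T$-Lipschitz representative of $Nz$. The form $\rho_{1/T}f^*\mu$ has bounded norm. By Lemma \ref{compare}(2), applied to $\g(1/T)$, the class $Nz$ is represented by a cycle $c'$ with $|c'_{\ell'}|\le CT^{k+\ell'-1}$. By the maximality of $\ell$, there is a linear functional on $\g^{1-k}$ which vanishes on boundaries and on all terms of length greater than $\ell$, and takes the value $1$ on $c$. Evaluating it on $c'$ gives $N\le CT^{k+\ell-1}$.
\end{proof}

\section{Maurer--Cartan forms on Euclidean space}

In this section, we construct Maurer--Cartan forms on large cubes whose amplitude is bounded away from a sparse system of walls. Let $\varphi$ be as in Theorem \ref{main}. We may assume that $n\ge2$, since otherwise a constant map will do.

Let $a=(\varphi\o\mathrm{id})[\mu_1]\in\Lambda^*\R^n\o V$, regarded as a constant form on $\R^n$. Take cohomology classes in the part of length $2$ of the Maurer--Cartan equation for $\mu$, and apply $\varphi$. This gives $\p_2a+\half[a,a]=0$, so that $a\in\MC(\R^n,\g(0))$.

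For $x\in\R^n$, let $\alpha^x$ be the Maurer--Cartan form for $\g$ given by Lemma \ref{radial}, with $\nu=a$ and the radial homotopy centred at $x$. It is defined on all of $\R^n$, and $\alpha^x_1=a$.

\begin{lemma}\label{standard}
  On a cube of side $K\ge1$ containing $x$ and $x'$, we have $|\alpha^x_\ell|\le CK^{\ell-2}$ for $\ell\ge2$. Moreover, $\alpha^{x'}=e^\xi\cdot\alpha^x$ on this cube, where $\xi_1=0$, $|\xi_\ell|\le CK^{\ell-1}$ and $|d\xi_\ell|\le CK^{\ell-2}$.
\end{lemma}
\begin{proof}
  Rescale by (B2), with $M=1$ and $r=K$. This fixes $a$, and $s=1/K$. The solution of the equation of Lemma \ref{radial} for $s=0$ is $a$ itself, so both rescaled forms are within $C/K$ of $a$. Apply Lemma \ref{compare}(1), and scale back.
\end{proof}

The estimate for $\alpha^x_\ell$ is better by a factor of $K$ than $(C,K)$-boundedness requires. This gain is what allows the walls to be sparse. Set
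\[
  \gamma=\frac1{2n},\qquad\theta=\frac{1+3\gamma/4}{1+\gamma}<1 .
\]
Let $\eps>0$ satisfy $(n+1)\eps\le3\gamma/4$; we impose one further condition on it in the next section. Let $\lambda$ be given by Proposition \ref{step}, and put
\[
  r_j=\lambda^j,\qquad K_j=r_j^{1+\gamma},\qquad W_j=K_j(\Z+\half)\subset\R .
\]
The \emph{walls of level $j$} are the hyperplanes on which some coordinate lies in $W_j$. We use only levels $j\ge j_0$, where $j_0$ is large. For $x\in\R^n$, let $r(x)=r_j$, where $j$ is the highest level such that $x$ is within $5r_j$ of a wall of level $j$; if there is none, let $r(x)=1$. Walls of level $j$ are at distance at least $K_j/2$ from the origin, so
\begin{equation}\label{growth}
  r(x)^{1+\gamma}\le C(1+|x|).
\end{equation}

\begin{proposition}\label{walls}
  For every $J>j_0$, there is a Maurer--Cartan form $\alpha\in\MC(X_J,\g)$ on the cube $X_J=[-r_J,r_J]^n$ such that
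  \[
    |\alpha_{\ell,w}(x)|\le C\,r(x)^{\eps w},\qquad \alpha_1=a+d\eta,\qquad|\eta(x)|\le C(1+|x|^\theta).
  \]
  The constant $C$ does not depend on $J$.
\end{proposition}
\begin{proof}
  For $j_0\le k\le j$, let
  \[
    d_{j,k}=r_j+3(r_{k+1}+\dotsb+r_j)\le5r_j .
  \]
  Call $x\in X_J$ \emph{$k$-regular} if, for all $j\in[k,J]$, its distance from the walls of level $j$ exceeds $d_{j,k}$. The components of the $k$-regular set are boxes of side at most $K_k$. Put $M_k(x)=M_0$ if $x$ is $k$-regular. Otherwise, put $M_k(x)=M_0\lambda^{\eps(j-k)}$, where $j$ is the highest level at which the condition fails. Here $M_0\ge1$ is a constant to be chosen.

  By descending induction on $k$, we construct forms $\alpha^{(k)}\in\MC(X_J,\g)$ such that
  \begin{enumerate}
  \item[(i)] $\alpha^{(k)}$ is $(M_k(x),r_k)$-bounded at almost every point $x$;
  \item[(ii)] on each component of the $k$-regular set, $\alpha^{(k)}=\alpha^x$ for some point $x$ of that component.
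  \end{enumerate}
  All of $X_J$ is $J$-regular, and we start with $\alpha^{(J)}=\alpha^0$. Note that, for $j_0$ large and $k>j_0$,
  \begin{equation}\label{gain}
    K_k^{\ell-1}\le r_k^{\ell-1/2}\le r_{k-1}^{\ell},\qquad 1\le\ell\le n .
  \end{equation}

  Suppose that $\alpha^{(k)}$ is given. Divide $X_J$ into cubes of side $r_k$, and let $A$ be the union of the closed $n$-cubes consisting of $k$-regular points. By Lemma \ref{standard} and \eqref{gain}, the form $\alpha^{(k)}$ is $(C_0,r_{k-1})$-bounded on $A$, with $C_0$ independent of $M_0$. We take $M_0\ge C_0$. For an $n$-cube $\sigma$, let $M(\sigma)$ be the maximum of $M_k$ on $\sigma$; for a lower cube, take the minimum of $M(\sigma)$ over the $n$-cubes containing it. Apply Proposition \ref{step}. The form is unchanged on $A$. On an $n$-cube $\sigma$ not in $A$, it becomes $(\lambda^\eps M(\sigma),r_{k-1})$-bounded. Since $d_{j,k-1}=d_{j,k}+3r_k$, we have $\lambda^\eps M(\sigma)\le M_{k-1}(x)$ for every $x\in\sigma$. Thus (i) holds for $k-1$.

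  To restore (ii), let $U$ be a component of the $(k-1)$-regular set, and let $U^+$ be its open $r_{k-1}$-neighbourhood in $X_J$, for the maximum norm. The boxes $U^+$ are disjoint, and each lies in $A$ and in a single component of the $k$-regular set. There, our form is some $\alpha^x$. Choose $x'\in U$, and let $\xi$ be the gauge of Lemma \ref{standard} taking $\alpha^x$ to $\alpha^{x'}$, on a cube of side $K_k$. Let $\chi$ be a $1/r_{k-1}$-Lipschitz cutoff function, equal to $1$ on $U$ and to $0$ outside $U^+$. By \eqref{gain}, the gauge $\chi\xi$ is $(C,r_{k-1})$-bounded. Apply these gauges, for all $U$, to obtain $\alpha^{(k-1)}$. On $U^+$, this form is $(C,r_{k-1})$-bounded, by (B1), and $C$ does not depend on $M_0$. If $M_0$ is large enough, both (i) and (ii) hold.

  Let $\alpha=\alpha^{(j_0)}$. Since $r_{j_0}$ is a constant, (i) gives the first estimate. The gauges $\chi\xi$ have no component of length $1$. Hence $\alpha_1=a+d\eta$, where $-\eta$ is the sum of the components of length $1$ of the gauges supplied by Proposition \ref{step}. At stage $k$, this gauge vanishes near $x$ unless $r_k\le r(x)$, and its component of length $1$ is at most $Cr(x)^{(n+1)\eps}r_k$. Summing over $k$, we find that $|\eta(x)|\le Cr(x)^{1+3\gamma/4}$, and we conclude by \eqref{growth}.
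\end{proof}

\section{Corrugating the walls}

It remains to remove the factor $r(x)^\eps$. We do this by pulling back along a self-map of $\R^n$ which contracts in every direction at the points that it sends near a wall. We begin with a single wall, writing points of $\R^n$ as $(x_1,\dotsc,x_{n-1},t)$.

\begin{lemma}\label{corrugate}
  There are constants $C$ and $c>0$, depending only on $n$, with the following property. For each $0<\delta<1$, there is a smooth map $G:\R^n\to\R^n$ which preserves the slab $|t|\le1$, is the identity outside it, moves points by at most $C$, and satisfies $\|DG\|\le C$. Furthermore, $\|DG(y)\|\le C\delta^c$ whenever $G(y)$ lies in the slab $|t|\le\delta$.
\end{lemma}
\begin{proof}
  We first construct a map $(u,v)$ of the $(x,t)$-plane. Let $\Gamma$ be the graph of a smooth $1$-periodic function $b$, with $|b|\le\frac14$, whose length over one period is $L\ge8$. Near $\Gamma$, let $u$ be $1/L$ times the arclength parameter of the nearest point of $\Gamma$. Then $u-x$ is periodic, and $|\nabla u|\le\frac18$ on $\Gamma$. Using a periodic cutoff, extend $u$ so that $u=x$ for $|t|\ge\half$. Let
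  \[
    v=\half\chi(t)\bigl(t-b(x)\bigr)^3+\bigl(1-\chi(t)\bigr)t ,
  \]
  where $0\le\chi\le1$ is smooth, equal to $1$ for $|t|\le\half$ and to $0$ for $|t|\ge1$. The zero set of $v$ is $\Gamma$, and $\nabla v$ vanishes there. By periodicity, there is a number $0<\tau<1$ such that the derivative of $(u,v)$ has norm at most $\half$ wherever $|v|\le\tau$.

  For $q\ge0$, let $A_q$ act by this map, scaled by $\tau^q$, in the $(x_i,t)$-plane, where $i\equiv q\pmod{n-1}$, and let it fix the other coordinates. Let $e\ge0$ be the largest integer with $\tau^{(n-1)e}\ge\delta$, and let
  \[
    G=A_{(n-1)e-1}\circ\dotsb\circ A_1\circ A_0 .
  \]
  Follow the orbit of a point. If its image under $A_q$ has $|t|>\tau^{q+1}$, then all later maps are the identity near that image. If not, then $DA_q$ has norm at most $\half$ on its plane, and is the identity on the other coordinates. So at most one factor of $DG$ has norm greater than $1$, and $\|DG\|\le C$. If $G(y)$ has $|t|\le\delta$, the second case occurs at every step. Each step then decreases the squared length of a vector by at least $\frac34$ of the squared length of its projection to the plane of that step. Any $n-1$ consecutive steps involve all of the coordinates, so together they have norm at most $\half$. Hence $\|DG(y)\|\le2^{-e}\le C\delta^c$. The displacement is at most $C\sum_q\tau^q$.
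\end{proof}

Choose $\eps'>0$ with $(1+\eps')^{n+1}\le1+\gamma/2$. The remaining condition on $\eps$ is $2\eps\le c\eps'$. Thus we choose $\eps'$, $\eps$, $\lambda$ and $j_0$, in that order.

\begin{proposition}\label{contract}
  There is a Lipschitz map $g:\R^n\to\R^n$ with $|g(y)-y|\le C(1+|y|^\theta)$, such that every point has a neighbourhood $U$ on which
  \[
    \Lip(g|_U)\cdot\sup\{r(x)^{2\eps}\mid\dist(x,g(U))\le1\}\le C .
  \]
\end{proposition}
\begin{proof}
  Let $B\subset\R$ be the union of the open $6r_j$-neighbourhoods of the sets $W_j$, $j\ge j_0$. By induction on $k$, the components of the union over $j\le k$ have length at most $24r_k$. Indeed, such a component contains at most one interval of level $k$, of length $12r_k$, and extends beyond it by at most $24r_{k-1}$ on each side. Since $W_k$ is at distance $K_k/2$ from $0$, every component $I$ of $B$ is bounded. If $j(I)$ is the highest level occurring in $I$, then $I$ has length at most $24r_{j(I)}$.

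  We first make room around these intervals. Put $T_j=r_j^{1+3\gamma/4}=K_j^\theta$, and let $S_I=\sum_jT_j\,\#(W_j\cap I)$. Then $T_{j(I)}\le S_I\le CT_{j(I)}$. Form a new line by inserting an interval of length $S_I$ at each end of each $I$. Let $\pi:\R\to\R$ be the $1$-Lipschitz map collapsing the inserted intervals, with $\pi(0)=0$. Denote by $\tilde I$ the copy of $I$ in the new line, and by $\hat I$ its union with the two inserted intervals. The intervals $\hat I$ have disjoint interiors. The number of points of $W_j$ between $0$ and $x$ is $|x|/K_j+O(1)$, and is zero if $K_j>2|x|$. It follows that
  \begin{equation}\label{slope}
    \pi(\Theta y)=y+O(1+|y|^\theta),\qquad\text{where }\Theta=1+2\sum_{j\ge j_0}T_j/K_j<\infty .
  \end{equation}

  Next, we separate the scales of the corrugations. Let $\sigma_0=2$ and $\sigma_q=\sigma_{q-1}^{1+\eps'}$. For a component $I$ of level $j=j(I)$ and a direction $1\le i\le n$, let $q(I,i)$ be the least $q\equiv i\pmod n$ with $\sigma_{q-1}\ge r_j$. For this $q$, we have $\sigma_q\le r_j^{1+\gamma/2}$, which is much smaller than $T_j$ when $j_0$ is large.

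  Define $G_q:\R^n\to\R^n$ as follows, where $i\equiv q\pmod n$. For each $I$ with $q(I,i)=q$, consider the slab on which the $i$th coordinate is within $\sigma_q$ of the centre of $\tilde I$. On this slab, let $G_q$ be the map of Lemma \ref{corrugate}, scaled by $\sigma_q$, with $\delta=C_1\sigma_{q-1}/\sigma_q$. Elsewhere, let it be the identity. We choose $C_1$ so large that the maps $G_{q'}$ with $q'<q$ together move points by at most $(C_1-12)\sigma_{q-1}$. On any bounded set, $G_q$ is the identity for all large $q$, so the composite
  \[
    \tilde g=G_1\circ G_2\circ G_3\circ\dotsb
  \]
  is a smooth map. The first map to move a point $y$ has $\sigma_q\le C(1+|y|^\theta)$, so $\tilde g$ moves $y$ by at most $C(1+|y|^\theta)$.

  Suppose that the orbit of $y$ lies, at step $q$, in the slab belonging to $I$ and $i$. From then on, its $i$th coordinate stays within $\sigma_q+C_1\sigma_{q-1}<T_{j(I)}$ of the centre of $\tilde I$. It therefore never enters another slab in direction $i$. So at most $n$ of the factors of $D\tilde g(y)$ differ from the identity, and $\|D\tilde g\|\le C$.

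  Now suppose that the $i$th coordinate of $\tilde g(y)$ lies in $\tilde I$, and let $q=q(I,i)$. Just after $G_q$ is applied, this coordinate is within $C_1\sigma_{q-1}=\delta\sigma_q$ of the centre of $\tilde I$. By Lemma \ref{corrugate},
  \[
    \|D\tilde g(y)\|\le C\delta^c\le C\sigma_{q-1}^{-c\eps'}\le Cr_{j(I)}^{-2\eps}.
  \]

  Let $g(y)$ be obtained from $\tilde g(\Theta y)$ by applying $\pi$ to each coordinate. The bound on $g(y)-y$ follows from \eqref{slope}. If $x$ is within distance $2$ of $g(y)$ and $r(x)=r_j>1$, then some coordinate of $g(y)$ lies in a component $I$ of $B$ with $j(I)\ge j$. The last estimate, together with the continuity of $D\tilde g$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  Fix an integer $R$, and choose $J$ so that $X_J$ contains $g([-R,R]^n)$. Let $\alpha$ be the form of Proposition \ref{walls}. Its component $\alpha_{\ell,w}$ has degree $w-\ell+1\ge w/2$. Hence Proposition \ref{contract} gives $\Dil(g^*\alpha)\le C$ on $[-R,R]^n$, with $C$ independent of $R$. The straight-line homotopy from the identity to $g$ provides a primitive of $g^*a-a$ of size $O(1+|y|^\theta)$. So $g^*\alpha_1-a$ also has such a primitive.

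  By Lemma \ref{compare}(1), we have $g^*\alpha\sim0$. Apply Theorem \ref{shadow} to a constant map, triangulating $[-R,R]^n$ at unit scale. We obtain a $C$-Lipschitz map $f_R:[-R,R]^n\to Y$, and a homotopy of bounded dilatation from $g^*\alpha$ to $f_R^*\mu$. Integrating its part of length $1$ along $[0,1]$ gives a bounded primitive of $f_R^*\mu_1-g^*\alpha_1$. Thus
  \[
    f_R^*\mu_1=a+d\eta_R,\qquad|\eta_R(y)|\le C(1+|y|^\theta),
  \]
  uniformly in $R$. Along a subsequence, $f_R$ converges locally uniformly to a Lipschitz map $f$, the forms $f_R^*\mu_1$ converge weakly to $f^*\mu_1$, and $\eta_R$ converges weakly to a form $\eta$ obeying the same bound. Therefore $f^*\mu_1=a+d\eta$. Every closed form of positive degree on $Y$ is a linear combination of the components of $\mu_1$, plus the differential of a bounded form, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{elliptic}]
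  Let $\varphi$ be an embedding. After composing with a reflection if necessary, $\varphi[\vol_Y]=v\,dx_1\dotsm dx_n$ with $v>0$. Let $f$ be the map of Theorem \ref{main}. Applying Stokes's theorem with a cutoff function which falls from $1$ to $0$ across a shell of unit width, we obtain
  \[
    \int_{B_R}f^*\vol_Y=v\,\vol(B_R)+O(R^{n-1+\theta}).
  \]
  Hence $Y$ is elliptic.

  The converse is due to Berdnikov, Guth and Manin \cite{BGM}; we recall the argument. Let $f_i(y)=f(R_iy)$, where the radii $R_i$ realize the positive asymptotic degree. For a closed $k$-form $\omega$, the forms $R_i^{-k}f_i^*\omega$ are closed and uniformly bounded, and they tend weakly to zero if $\omega$ is exact. Products of bounded closed forms are weakly continuous. Passing to a subsequence, we obtain a morphism of algebras from $H^*(Y;\R)$ to the bounded forms on the unit ball, which is nonzero on $[\vol_Y]$. Evaluation at a suitable point gives a morphism to $\Lambda^*\R^n$ with the same property, and this is injective by Poincar\'e duality.
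\end{proof}

\end{document}
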